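\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbf{k}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Rigidity matroids up to one dimension]{Rigidity matroids up to one dimension: deterministic algorithms and tensor codes over small fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

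\begin{abstract}
We solve several problems about rigidity matroids at the cost of one extra dimension. For graph rigidity, symmetric and rectangular matrix completion, and hyperconnectivity, we give a deterministic algorithm, polynomial for every fixed $d$, which certifies either dependence in dimension $d$ or independence in dimension $d+1$. When $d$ is not fixed, we give a polynomial time approximation scheme. For fixed $a$ and $b$, we show that there are tensor codes over fields of polynomial size which, with one more parity check in each direction, correct every erasure pattern that an $(m,n,a,b)$ maximally recoverable tensor code corrects. We also prove that, up to one dimension, the completion matroids agree in all characteristics exceeding a function of $d$, and that counting edges decides independence for graphs of large girth.
\end{abstract}

\maketitle

\section{Introduction}

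Place the vertices of a graph generically in $\mathbb{R}^d$. The graph is \emph{independent} if its edge lengths can be perturbed freely, and the independent graphs on $n$ vertices form the \emph{rigidity matroid} $\mathcal{R}_n(d)$. Maxwell \cite{Maxwell} observed that independent graphs are sparse. In the plane, the appropriate count is also sufficient \cite{PG,Laman}, and this leads to a fast algorithm. In higher dimensions counting fails, and no combinatorial characterization or deterministic polynomial time algorithm is known which works in every fixed dimension. See \cite{CJJT} for a survey.

Three other families of matroids pose the same difficulty. The \emph{symmetric matrix completion matroid} $\mathcal{S}_n(d)$ records which entries of a symmetric matrix of rank $d$ can be prescribed generically. Kalai's \emph{hyperconnectivity matroid} $\mathcal{H}_n(d)$ \cite{Kalai} is its skew-symmetric counterpart. The \emph{bipartite rigidity matroid} $\mathcal{B}_{m,n}(a,b)$ of Kalai, Nevo, and Novik \cite{KNN} governs the completion of $m\times n$ matrices of rank $d$ when $a=b=d$. Definitions are given in Section~\ref{sec:definitions}.

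Brakensiek, Dhar, Gao, Gopi, and Larson \cite{BDGGL} proved that these three families are dual to the matroids of symmetric, wedge, and tensor products of generic vectors. They then studied three questions about $\mathcal{B}_{m,n}(a,b)$. Can independence be tested in deterministic polynomial time? Does the matroid depend on the characteristic? When does counting edges suffice? They gave an algorithm for $m-a\le 3$. They showed that the characteristic is irrelevant when $m-a\le 3$, $a\le 1$, or $a=b=2$, the last case building on \cite{Bernstein}. They also found the parameters for which counting describes the whole matroid.

\subsubsection*{Erasure correction.}
An $(m,n,a,b)$ \emph{tensor code} consists of the $m\times n$ matrices whose columns satisfy $a$ fixed parity checks and whose rows satisfy $b$ fixed parity checks. A pattern $E\subseteq[m]\times[n]$ is \emph{correctable} if no nonzero codeword is supported on $E$. Generic checks in characteristic $0$ correct exactly the independent sets of $\mathcal{B}_{m,n}(a,b)$ \cite{BDGGL}, and no choice of checks over any field corrects more. A code over a finite field which does as well as generic checks is \emph{maximally recoverable} \cite{GHKSWY}.

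This raises a fourth question: how large must the field be? For fixed $a$ and $b$, a union bound gives a field of size $(m+n)^{O(m+n)}$. We know of no subexponential bound in the literature when $a,b\ge 2$ and both $m$ and $n$ grow. When the redundancy is proportional to the length, exponential size is necessary \cite{BDG,AGLa}. See \cite{BG} for a survey.

\medskip

We address all four questions, in every dimension, by allowing the dimension to increase by one. For $\mathcal{B}_{m,n}(a,b)$, the \emph{dimension} is $d=\max(a,b)$, and increasing it by $k$ means passing to $\mathcal{B}_{m,n}(a+k,b+k)$. We write $N$ for the number of vertices, which is $n$ or $m+n$.

\begin{theorem}\label{thm:algorithm}
Let $\mathcal{M}(d)$ be any of the four families above, and let $1\le d,k\le N$.
\begin{enumerate}
\item\label{fpt} There is a deterministic algorithm which, given a set of edges $E$, correctly reports either that $E$ is dependent in $\mathcal{M}(d)$ or that $E$ is independent in $\mathcal{M}(d+1)$. It runs in time $f(d)N^{O(1)}$ for a function $f$.
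\item\label{ptas} With $\mathcal{M}(d+k)$ in place of $\mathcal{M}(d+1)$, there is such an algorithm running in time $N^{O(1+d^2/k^2)}$.
\end{enumerate}
\end{theorem}

The least dimension in which $E$ is independent is called its \emph{generic completion rank} in the context of matrix completion. Vertex degrees determine it up to a factor of $2$. By Theorem~\ref{thm:algorithm}, it can be found to within $1$ in polynomial time when it is bounded. In general, it can be found to within a factor of $1+\epsilon$, up to rounding, in time $N^{O(1/\epsilon^2)}$.

For $\mathcal{B}_{m,n}(a,b)$ with $a$ and $b$ fixed, Brakensiek, Chen, Dhar, and Zhang \cite{BCDZ} gave an exact polynomial time algorithm conditional on a conjecture of Mason. Tyomkyn disproved that conjecture \cite{TyoB}, and he argues in another preprint \cite{TyoA} that the algorithm is correct regardless. For fixed $a$ and $b$, that statement is sharper than the bipartite case of Theorem~\ref{thm:algorithm}. We do not use it, and the algorithm does not apply to the other three families or to growing $a$ and $b$.

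Our second main result gives one code, over a field of polynomial size, which works for all patterns at once.

\begin{theorem}\label{thm:codes}
Fix $a,b\ge 1$. For every sufficiently large prime $p$ there is a constant $K=K(a,b,p)$ with the following property. If $q\ge (m+n)^K$ is an even power of $p$, then some $(m,n,a+1,b+1)$ tensor code over $\mathbb{F}_q$ corrects every independent set of $\mathcal{B}_{m,n}(a,b)$.
\end{theorem}

For comparison, decoding one row or column at a time achieves this with $2a-1$ and $2b-1$ checks. That a little slack in the parameters can bring the field size down from exponential to polynomial was discovered for list decoding of Reed--Solomon codes \cite{GZ,AGLb}. Our method is different.

Next we consider the characteristic. Let $\rk^p_d$ be the rank function of $\mathcal{S}_n(d)$, $\mathcal{H}_n(d)$, or $\mathcal{B}_{m,n}(a,b)$ when the defining matrix is read in characteristic $p$. In the bipartite case, \cite[Conjecture 5.4]{BDGGL} would imply that $\rk^p_d=\rk^0_d$. The following bound does not involve $m$ or $n$.

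\begin{theorem}\label{thm:char}
If $p\ge (2d)^{(d+1)^2}$, then $\rk^p_d(E)\le\rk^0_d(E)\le\rk^p_{d+1}(E)$ for every $E$.
\end{theorem}

Finally, counting is correct up to one dimension when there are no short cycles.

\begin{theorem}\label{thm:girth}
For every $d$ there is $g$ such that the following hold for every graph $G$ of girth at least $g$.
\begin{enumerate}
\item If each subgraph of $G$ on $u$ vertices has at most $du$ edges, then $G$ is independent in $\mathcal{R}_n(d+1)$, $\mathcal{S}_n(d+1)$, and $\mathcal{H}_n(d+1)$.
\item If $G\subseteq[m]\times[n]$ has at most $b|S|+a|T|$ edges in each rectangle $S\times T$, and $a,b\le d$, then $G$ is independent in $\mathcal{B}_{m,n}(a+1,b+1)$.
\end{enumerate}
\end{theorem}

For example, every $2d$-regular graph of large girth is independent in $\mathbb{R}^{d+1}$. No such graph is independent in $\mathbb{R}^d$.

The reason that one dimension helps is that a circuit is very far from independent in the dimension below.

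\begin{theorem}\label{thm:drop}
Let $C$ be a union of circuits in dimension $d+k$ and characteristic $p$, where $p\ne 2$ in the symmetric case. Then
\[
\rk^p_d(C)\le\Big(1-\frac{k^2}{2(d+k)^2}\Big)\rk^p_{d+k}(C).
\]
\end{theorem}

\begin{example}
Let $D=d+k$. The complete bipartite graph $\mathrm{K}_{D+1,D+1}$ is a circuit for the parameters $(D,D)$, of rank $D(D+2)$. For the parameters $(d,d)$, its rank is smaller by $k(k+2)$. So the order of magnitude in Theorem~\ref{thm:drop} cannot be improved.
\end{example}

Theorem~\ref{thm:drop} converts approximate information about ranks into exact information about independence, and ranks are much easier to approximate. Qualitative comparisons between circuits in consecutive dimensions appear in \cite{GGJ}. Differentiating a stress with respect to the configuration, as we do, is familiar from work on global rigidity \cite{Connelly}. Our local search combines the approximation scheme for the rank of a symbolic matrix in \cite{BJP,BBDJ} with a potential function modeled on Geelen's \cite{Geelen}. Section~\ref{sec:local} adapts the spectral method of L\"uck \cite{Luck}; see also \cite{Lyons}. Section~\ref{sec:codes} uses interpolation on curves with many points, an idea of Chudnovsky and Chudnovsky \cite{CC}.

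We do not settle any of the four questions without the extra dimension. The constants $f(d)$, $K$, and $g$ are very large, and we have not optimized them. Other limitations are discussed in Section~\ref{sec:conjectures}.

\section{Rigidity matroids and their stresses}\label{sec:definitions}

In this section, we describe the matroids in a common notation and prove two lemmas.

\subsection{Definitions}
Let $\F$ be a field of characteristic $p\ge 0$. We consider three types of problem. Each has a vertex set $V$ of size $N$ and, for each set of edges $E$, a space $\F^E$ of $V\times V$ matrices supported on $E$.
\begin{itemize}
\item \emph{Symmetric type.} Here $V=[n]$, loops are allowed, and the matrices are symmetric. We assume that $p\ne 2$.
\item \emph{Skew type.} Here $V=[n]$, there are no loops, and the matrices are alternating.
\item \emph{Bipartite type.} Here $V=[m]\sqcup[n]$, the edges lie in $[m]\times[n]$, and the matrices are symmetric.
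\end{itemize}
In the first two types, a \emph{configuration} of dimension $d$ is a $V\times d$ matrix $P$. In the bipartite type, it is a block diagonal matrix with an $m\times a$ block and an $n\times b$ block. The entries which are not required to be zero are the \emph{coordinates} of $P$.

A \emph{stress} is a matrix $\Omega\in\F^E$ with $\Omega P=0$. In the bipartite type, the two blocks of $P$ hold the parity checks of a tensor code, and the stresses are the codewords supported on $E$.

Let $R_E(P)$ be the matrix of the linear map $\Omega\mapsto\Omega P$. Its columns are indexed by $E$, and its rows by pairs $(v,\alpha)$, where $v$ is a vertex and $\alpha$ is a column of $P$. The entry in row $(v,\alpha)$ and column $uv$ is $\pm P_{u\alpha}$, and the entry is $0$ if the edge does not contain $v$. In the bipartite type we discard the rows which vanish identically, leaving $b$ rows at each vertex of $[m]$ and $a$ rows at each vertex of $[n]$. In all types there are at most $d$ rows at each vertex. Each column has at most $2d$ nonzero entries, and each of these is a coordinate up to sign.

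Let $\rk_P(E)$ be the rank of $R_E(P)$, and let $\rk^p_d(E)$ be its rank when the coordinates are indeterminates. Then $\rk_P(E)\le\rk^p_d(E)\le\rk^0_d(E)$. In the three types, $\rk^0_d$ is the rank function of $\mathcal{S}_n(d)$, $\mathcal{H}_n(d)$, and $\mathcal{B}_{m,n}(a,b)$ respectively \cite[Section 2.1]{BDGGL}. We use these matrices as the definition for all values of the parameters.

A graph is independent in $\mathcal{R}_n(d)$ if and only if it is independent in $\mathcal{S}_n(d+1)$ after a loop is added at every vertex \cite[Theorem 2.4]{GrossSullivant}. So our statements about $\mathcal{R}_n(d)$ follow from those about the symmetric type.

If the equation $\Omega P=0$ is replaced by $P^t\Omega P=0$, then a generic $P$ gives the symmetric power, wedge power, and tensor matroids of \cite{BDGGL}. We call these the \emph{linear algebraic versions}. They appear only in Section~\ref{sec:drop}.

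\subsection{Two lemmas}

\begin{lemma}\label{lem:local}
Let $A$ be a matrix over a local ring $(\mathcal{O},\mm)$ whose reduction modulo $\mm$ has rank $r$.
\begin{enumerate}
\item\label{det} If $A$ is $s\times s$, then $\det A\in\mm^{s-r}$.
\item\label{free} If all minors of $A$ of size $r+1$ vanish, then $\ker A$ is a free direct summand, and its formation commutes with base change.
\end{enumerate}
\end{lemma}

\begin{proof}
Invertible row and column operations bring $A$ to the block diagonal form $\operatorname{diag}(\Id_r,A')$, where $A'$ has entries in $\mm$. This gives (\ref{det}). In the situation of (\ref{free}), we have $A'=0$.
\end{proof}

The next lemma says that stresses with large support have large rank. It holds for every configuration, however special.

\begin{lemma}\label{lem:stressrank}
Let $P$ be a configuration of dimension $D$, and let $S\subseteq\F^E$ be its space of stresses. Let $W$ be the sum of the column spaces of the elements of $S$. Let $U$ be the set of vertices which lie on an edge in the support of some element of $S$. Then $|U|\le(D+1)\dim W$.
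\end{lemma}

\begin{proof}
We may assume that $\F$ is infinite. Then some $w\in W$ has support exactly $U$. Let $\mathcal{A}$ be the space of diagonal matrices $T$, supported on $U$, such that $y^tTP=0$ for all $y\in W$. This is at most $D\dim W$ linear conditions. In the bipartite type, this bound holds because $W$ has a basis of vectors which are each supported on one side. So $\dim\mathcal{A}\ge|U|-D\dim W$.

Let $T\in\mathcal{A}$ and $\Omega\in S$. The rows of $\Omega$ lie in $W$, so $\Omega TP=0$, and therefore $T\Omega+\Omega T\in S$. The columns of $T\Omega+\Omega T$ and of $\Omega T$ lie in $W$, so those of $T\Omega$ do as well. Thus $TW\subseteq W$, and $T\mapsto Tw$ is an injection $\mathcal{A}\to W$.
\end{proof}

\section{Circuits in a lower dimension}\label{sec:drop}

In this section, we prove Theorem~\ref{thm:drop} and Theorem~\ref{thm:algorithm}(\ref{ptas}). Set
\[
D=d+k\qquad\text{and}\qquad\theta=\frac{k^2}{2D^2}.
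\]
When $k\ge 2$, the results hold for the linear algebraic versions too, and the proofs cover both cases. For $k\ge2$ we use only three properties of the equations:
\begin{itemize}
\item The entries of $R_E(P)$ are polynomials of degree at most $2$ in the coordinates.
\item If $\Omega$ is a stress of $P$ and $T$ is an invertible diagonal matrix, then $T^{-1}\Omega T^{-1}$ is a stress of $TP$.
\item If $P'$ is obtained from $P$ by deleting columns, then the equations for $P'$ are among those for $P$.
\end{itemize}

\subsection{Stable configurations}
Let $P$ be a configuration of dimension $D$. Let $Z=(z_{v\alpha})$ be a configuration of the same shape whose coordinates are indeterminates, and let $\mm\subseteq\F[Z]$ be the ideal which they generate. Set $\mathcal{X}=\{E\}\cup\{E\setminus e:e\in E\}$.

\begin{definition}
The configuration $P$ is \emph{$\ell$-stable} for $E$ if, for each $X\in\mathcal{X}$, every minor of $R_X(P+Z)$ of size $\rk_P(X)+1$ lies in $\mm^{\ell+1}$.
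\end{definition}

\begin{proposition}\label{prop:stable}
Suppose that $P$ is $\ell$-stable for $E$, with $\ell\ge 4$. Let $C\subseteq E$ be the union of the supports of the stresses of $P$. Then
\[
\Big(1-\frac{2}{\ell-1}\Big)\rk^p_d(C)\le(1-\theta)\rk_P(C).
\]
\end{proposition}

\begin{proof}
Let $S$ be the space of stresses, let $\nu=\dim S$, and let $r=\rk_P(C)=|C|-\nu$. Set $\mathcal{O}=\F[Z]/\mm^{\ell+1}$. By Lemma~\ref{lem:local}(\ref{free}), the stresses of $P+Z$ over $\mathcal{O}$ have a basis $\Omega^1(Z),\dotsc,\Omega^\nu(Z)$ whose constant terms form a basis of $S$.

If $e\notin C$, the same argument applied to $E\setminus e$ gives $\nu$ stresses over $\mathcal{O}$ which vanish on $e$ and whose constant terms span $S$. By Nakayama's lemma, they generate all stresses over $\mathcal{O}$. So every $\Omega^i(Z)$ is supported on $C$.

We regard $\Omega^i(Z)$ as a polynomial of degree at most $\ell$, and we write $\Omega^i_\mu\in\F^C$ for the coefficient of a monomial $\mu$. For a set $I$ of columns of $P$, let $S_I$ be the span of the $\Omega^i_\mu$ such that $\deg\mu\le 2$ and all variables of $\mu$ lie in columns from $I$. Note that $S\subseteq S_I$. Call $I$ \emph{admissible} if it consists of $k$ columns or, in the bipartite type, of $k$ columns from each block.

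\begin{claim}\label{claim:jets}
There is an admissible $I$ with $\dim S_I\ge\nu+\theta r$.
\end{claim}

\begin{proof}
Call a monomial \emph{short} if it has degree at most $2$ and, in the bipartite type, degree at most $1$ in each block. We first show that the $\Omega^i_\mu$ with $\mu$ short span $\F^C$.

Let $uv\in C$ with $u\ne v$, and choose $\Omega\in S$ with $\Omega_{uv}\ne 0$. Let $\pi_u$ be the diagonal matrix with a single $1$ at $u$. Over the ring $A=\F[s,t]/(s^2,t^2)$, set $T=\Id+s\pi_u+t\pi_v$. The substitution $Z=(T-\Id)P$ defines a homomorphism $\mathcal{O}\to A$, and $T^{-1}\Omega T^{-1}$ is a stress of $TP$. By Lemma~\ref{lem:local}(\ref{free}),
\[
T^{-1}\Omega T^{-1}=\sum_{i=1}^{\nu}c_i\,\Omega^i\big((T-\Id)P\big)\qquad\text{for some }c_i\in A.
\]
Only the monomials $1$, $z_{u\alpha}$, $z_{v\beta}$, and $z_{u\alpha}z_{v\beta}$ survive the substitution, and these are short. The coefficient of $st$ on the left is $\pi_u\Omega\pi_v+\pi_v\Omega\pi_u$, which has support exactly $\{uv\}$. So the basis vector of $uv$ lies in the span.

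For a loop at $v$ in $C$, choose $\Omega\in S$ with $\Omega_{vv}\neq0$ and take $T=\Id+s\pi_v$. The coefficient of $s$ in $T^{-1}\Omega T^{-1}$ lies in the span by the same argument. It has entry $-2\Omega_{vv}\ne 0$ on the loop, and the rest of its support consists of edges of $C$ which are not loops. So the $\Omega^i_\mu$ with $\mu$ short span $\F^C$.

Choose $r$ of them which form a basis of $\F^C/S$, and choose an admissible $I$ uniformly at random. In the bipartite type, each basis element lies in $S_I$ with probability at least $k^2/D^2$. In the other types, the probability is at least $k(k-1)/(D(D-1))$, which is at least $\theta$ if $k\ge 2$. Averaging proves the claim in these cases.

It remains to treat $k=1$ in the symmetric and skew types. Let $x$ be the last column of $P$, and let $I=\{D\}$. The coefficient of $z_{vD}$ in the last column of the equation $\Omega^i(Z)(P+Z)=0$ shows that $-\Omega^i_{z_{vD}}x$ is the $v$th column of $\Omega^i(0)$. So the map $S_I\to\F^V$ given by $\Omega\mapsto\Omega x$ kills $S$, and its image contains the space $W$ of Lemma~\ref{lem:stressrank}. In the notation of that lemma, $r\le D|U|$. Hence
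\[
\dim S_I-\nu\ge\dim W\ge\frac{|U|}{D+1}\ge\frac{r}{D(D+1)}\ge\theta r.\qedhere
\]
\end{proof}

Fix such an $I$. Let $P'$ and $Z'$ be obtained from $P$ and $Z$ by deleting the columns in $I$, so they have dimension $d$. Let $Z''$ consist of the deleted variables, let $\mm'$ be the ideal generated by $Z'$, and set $R'=R_C(P'+Z')$.

The entries of $R'\,\Omega^i(Z)$ lie in $\mm^{\ell+1}$, and $R'$ does not involve $Z''$. Take the coefficient of a monomial of degree at most $2$ in $Z''$. This shows that every element of $S_I$ is the constant term of a vector $\omega\in\F[Z']^C$ for which $R'\omega$ has entries in $(\mm')^{\ell-1}$.

Choose such lifts for a basis of $S_I$. Add constant vectors to obtain the columns of a square matrix $G$ which is invertible at $Z'=0$. All but $|C|-\dim S_I\le(1-\theta)r$ of the columns of $R'G$ have entries in $(\mm')^{\ell-1}$. Apply the Cauchy--Binet formula to $R'=(R'G)G^{-1}$ in the local ring at the origin. We find that every minor of $R'$ of size $s$ vanishes at the origin to order at least $(\ell-1)(s-(1-\theta)r)$.

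For $s=\rk^p_d(C)$, one of these minors is a nonzero polynomial of degree at most $2s$. So $(\ell-1)(s-(1-\theta)r)\le 2s$, which is the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
Let $E=C$, and let the coordinates of $P$ be algebraically independent over the prime field. Then $P$ is $\ell$-stable for every $\ell$, and the supports of its stresses cover $C$. Let $\ell\to\infty$ in Proposition~\ref{prop:stable}.
\end{proof}

We will apply Theorem~\ref{thm:drop} in the following form.

\begin{corollary}\label{cor:criterion}
If $\rk^p_d(X)\ge(1-\theta)|X|$ for every $X\subseteq E$, then $E$ is independent in dimension $d+k$ and characteristic $p$.
\end{corollary}

\begin{proof}
A circuit $C\subseteq E$ would satisfy $\rk^p_d(C)\le(1-\theta)(|C|-1)<(1-\theta)|C|$.
\end{proof}

\subsection{Local search}

\begin{theorem}\label{thm:search}
Let $\F$ be $\mathbb{Q}$ or a finite field with more than $2|E|(|E|+1)$ elements. There is a deterministic algorithm which finds a configuration $P$ of dimension $D$ over $\F$ with $\rk_P(E)\ge\rk^p_d(E)$. It uses $(ND)^{O(D^2/k^2)}$ field operations. Over $\mathbb{Q}$, the same bound holds for bit operations.
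\end{theorem}

\begin{proof}
Let $\Lambda\subseteq\F$ have $2|E|(|E|+1)+1$ elements. Over $\mathbb{Q}$, take the smallest positive integers. Set $\ell=\lceil 2/\theta\rceil+1$ and $\Phi(P)=\sum_{X\in\mathcal{X}}\rk_P(X)$. Start with any configuration whose coordinates lie in $\Lambda$. As long as $\Phi$ can be increased by changing at most $\ell$ coordinates to other values in $\Lambda$, make such a change. There are at most $|E|(|E|+1)$ rounds, and each examines $(ND)^{O(\ell)}$ configurations.

Let $P$ be the final configuration, and replace any set of at most $\ell$ coordinates by indeterminates. None of the ranks in the definition of $\Phi$ decreases. For each $X\in\mathcal{X}$, choose a nonzero minor of maximal size. The product of these minors has degree less than $|\Lambda|$, so it is nonzero at some point with coordinates in $\Lambda$. Since $\Phi$ cannot be increased, none of the ranks has gone up.

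It follows that a minor of $R_X(P+Z)$ of size $\rk_P(X)+1$ has no monomial involving at most $\ell$ variables. So $P$ is $\ell$-stable. As $2/(\ell-1)\le\theta$, Proposition~\ref{prop:stable} gives $\rk^p_d(C)\le\rk_P(C)$. No stress of $P$ uses an edge of $E\setminus C$, so
\[
\rk^p_d(E)\le\rk^p_d(C)+|E\setminus C|\le\rk_P(C)+|E\setminus C|=\rk_P(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}(\ref{ptas})]
Apply Theorem~\ref{thm:search} over $\mathbb{Q}$. If $\rk_P(E)=|E|$, then $E$ is independent in dimension $d+k$. Otherwise $\rk^0_d(E)<|E|$.
\end{proof}

\begin{remark}\label{rem:spanning}
By \cite[Theorem 1.1]{BDGGL}, a graph on $n>d$ vertices is rigid in $\mathbb{R}^d$ if and only if its complement is independent in the symmetric power matroid of dimension $n-d-1$. So the linear algebraic version of Theorem~\ref{thm:search} approximates the largest such $d$ for which a graph is rigid. The additive error is $\max(2,\lceil\epsilon n\rceil)$, and the running time is $n^{O(1/\epsilon^2)}$.
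\end{remark}

\section{Characteristic independence}

In this section, we prove Theorem~\ref{thm:char}. Reduction modulo a large prime can destroy only a small fraction of the rank.

\begin{lemma}\label{lem:modp}
Let $M$ be a matrix with at most $c$ nonzero entries in each column, each of which is a variable up to sign. If $M$ has rank $s$ in characteristic $0$, then its rank in characteristic $p$ is at least $s\big(1-\frac{\log c}{2\log p}\big)$.
\end{lemma}

\begin{proof}
Choose a nonsingular $s\times s$ submatrix, with determinant $F\in\mathbb{Z}[x]$. By Hadamard's inequality, $|F|\le c^{s/2}$ when all variables lie on the unit circle. So the coefficients of $F$ have absolute value at most $c^{s/2}$. Suppose that the submatrix has rank $s-\nu$ modulo $p$. By Lemma~\ref{lem:local}(\ref{det}) for the ring $\mathbb{Z}[x]_{(p)}$, every coefficient of $F$ is divisible by $p^\nu$. Hence $p^\nu\le c^{s/2}$.
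\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
It suffices to show that a set $E$ with $\rk^0_d(E)=|E|$ is independent in dimension $d+1$ and characteristic $p$. For $X\subseteq E$, Lemma~\ref{lem:modp} with $c=2d$ gives
\[
\rk^p_d(X)\ge\Big(1-\frac{1}{2(d+1)^2}\Big)|X|.
\]
Apply Corollary~\ref{cor:criterion} with $k=1$.
\end{proof}

\section{Locality of the rank}\label{sec:local}

In this section, we prove Theorem~\ref{thm:girth} and Theorem~\ref{thm:algorithm}(\ref{fpt}). Both rest on the fact that, in characteristic $0$, the rank can be estimated by looking at boundedly many columns at a time.

\subsection{Comparing two random matrices}

\begin{lemma}\label{lem:compare}
For every $c\ge 1$ and $0<\epsilon<1$, there are $J$ and $\delta>0$ with the following property. Let $M$ be a nonsingular $s\times s$ matrix with at most $c$ nonzero entries in each column, each of which is a Laurent monomial up to sign. Make $M$ random by choosing the variables independently and uniformly on the unit circle. Let $\widetilde M$ be a random complex matrix with the same zero pattern, whose nonzero entries have absolute value $1$.

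Suppose that, for every set of at most $J$ columns, the joint distributions of these columns in $M$ and in $\widetilde M$ differ by at most $\delta$ in total variation. Then $\EE\rank\widetilde M\ge(1-\epsilon)s$.
\end{lemma}

\begin{proof}
Set
\[
\Delta=\lceil 3c/\epsilon\rceil,\qquad B=c\Delta,\qquad J=\lceil B^{3/\epsilon}\rceil,\qquad\delta=\frac{\epsilon}{3\cdot 2^{J+1}}.
\]
At most $\epsilon s/3$ rows have more than $\Delta$ nonzero entries. Delete them, and delete the same number of columns so that a nonsingular submatrix $A$ of $M$ remains. Let $\widetilde A$ be the corresponding submatrix of $\widetilde M$. The squared operator norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum. So the eigenvalues of $A^*A$ and of $\widetilde A^*\widetilde A$ lie in $[0,B]$.

The determinant of $A$ is a nonzero Laurent polynomial with integer coefficients. Jensen's formula, applied one variable at a time, gives $\EE\log|\det A|\ge 0$. If $\lambda_i$ are the eigenvalues of $A^*A$, then $\EE\sum_i\log(B/\lambda_i)\le s\log B$. For $0<\lambda\le B$, we have
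\[
\log(B/\lambda)=\sum_{j\ge 1}\frac{(1-\lambda/B)^j}{j}\ge(1-\lambda/B)^J\log J.
\]
Therefore $\EE\tr(\Id-A^*A/B)^J\le s\log B/\log J\le\epsilon s/3$.

For $j\le J$, the expansion of $\tr(A^*A)^j$ has at most $sB^j$ nonzero terms. Each has absolute value $1$ and involves at most $j$ columns. So the expectations of $\tr(A^*A)^j$ and $\tr(\widetilde A^*\widetilde A)^j$ differ by at most $2\delta sB^j$. By the binomial theorem,
\[
\EE\dim\ker\widetilde A\le\EE\tr(\Id-\widetilde A^*\widetilde A/B)^J\le\frac{\epsilon s}{3}+2^{J+1}\delta s=\frac{2\epsilon s}{3}.
\]
As $\widetilde A$ has size at least $(1-\epsilon/3)s$, the result follows.
\end{proof}

\subsection{Graphs of large girth}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
We allow loops in the symmetric type, and we ignore them when computing the girth. This covers $\mathcal{R}_n(d+1)$, because adding all loops to a graph which satisfies the count for $d$ gives one which satisfies the count for $d+1$. In the bipartite type we may assume that $d=\max(a,b)$. Let $\theta=1/(2(d+1)^2)$. Take $J$ from Lemma~\ref{lem:compare} with $c=2d$ and $\epsilon=\theta$, and suppose that the girth exceeds $J$. By Corollary~\ref{cor:criterion}, it suffices to show that $\rk^0_d(X)\ge(1-\theta)|X|$ for every set $X$ of edges of $G$.

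By the hypothesis and Hall's theorem, there is an injection $\sigma$ from $X$ to the rows of $R_X$ such that $\sigma(e)$ is a row at a vertex of $e$. Choose independent uniform points $x_{v\alpha}$ of the unit circle for all pairs $(v,\alpha)$, and use $x_{v\alpha}$ as the $(v,\alpha)$ coordinate of $P$ whenever there is one. Let $\widetilde M$ be the square submatrix of $R_X(P)$ with rows $\sigma(X)$, with row $(v,\alpha)$ divided by $x_{v\alpha}$. Its entry in row $(v,\alpha)$ and column $uv$ is $\pm x_{u\alpha}/x_{v\alpha}$.

Orient each edge $e=uv$ which is not a loop. Define $M$ by replacing $x_{u\alpha}/x_{v\alpha}$ and its inverse by a new variable $y_{e\alpha}$ and its inverse. Any $J$ edges form a forest together with some loops. The ratios along the edges of a forest are independent and uniform, so any $J$ columns have the same joint distribution in $M$ and in $\widetilde M$.

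In the expansion of $\det M$, the monomial of a term determines the row matched to each edge which is not a loop. It then determines the row matched to each loop, as each vertex has at most one loop. So the term given by $\sigma$ does not cancel, and $M$ is nonsingular. Lemma~\ref{lem:compare} now gives $\rk^0_d(X)\ge\EE\rank\widetilde M\ge(1-\theta)|X|$.
\end{proof}

\subsection{A small set of test configurations}
A family of maps $h\colon V\to[Q]$ is \emph{$\eta$-universal} if any two distinct vertices have the same image under at most an $\eta$ fraction of its members. Given such a map $h$ and a $Q\times 2d$ matrix $Y$, let $P(h,Y)$ be the configuration of dimension $d$ whose $(v,\alpha)$ coordinate is $Y_{h(v),\alpha}$.

\begin{proposition}\label{prop:hash}
For every $d$ and $0<\epsilon<1$, there are constants $\eta>0$, $L$, and $p_0$ with the following property. Suppose that $p=0$ or $p>p_0$. Choose $h$ uniformly from an $\eta$-universal family, and choose the entries of $Y$ independently and uniformly from $\{1,\dotsc,L\}\subseteq\F$. If $\rk^0_d(X)=|X|$, then
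\[
\EE\rk_{P(h,Y)}(X)\ge(1-\epsilon)|X|.
\]
\end{proposition}

\begin{proof}
Take $J$ and $\delta$ from Lemma~\ref{lem:compare} with $c=2d$ and $\epsilon/3$ in place of $\epsilon$. Set $\eta=\delta/(2J^2)$ and $L=\lceil 3/\epsilon\rceil$. Let $M$ be a nonsingular $|X|\times|X|$ submatrix of $R_X$, with indeterminate coordinates. Let $M_h$ be its value at $P(h,Y)$, with the entries of $Y$ indeterminate.

Any $J$ columns involve at most $2J$ vertices, and $h$ is injective on these with probability at least $1-\delta$. So Lemma~\ref{lem:compare} applies, with $\widetilde M$ equal to $M_h$ for a random $h$ and for independent uniform entries of $Y$ on the unit circle. Thus the rank of $M_h$ in characteristic $0$ is at least $(1-\epsilon/3)|X|$ on average over $h$.

Choose $p_0\ge L$ with $p_0\ge(2d)^{3/(2\epsilon)}$. By Lemma~\ref{lem:modp}, passing to characteristic $p>p_0$ lowers the rank of each $M_h$ by at most $\epsilon|X|/3$.

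Finally, fix $h$ and a nonzero minor $F$ of $M_h$ of maximal size over $\F$. By Lemma~\ref{lem:local}(\ref{det}), specializing $Y$ lowers the rank by at most the multiplicity of $F$ at the chosen point. The average multiplicity of a nonzero polynomial on a grid of side $L$ is at most its degree divided by $L$ \cite{DKSS}. Here this is at most $\epsilon|X|/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}(\ref{fpt})]
Apply Proposition~\ref{prop:hash} over $\mathbb{Q}$ with $\epsilon=\theta=1/(2(d+1)^2)$. Take $Q=\lceil 1/\eta\rceil$. Carter and Wegman \cite{CW} give an explicit $\eta$-universal family of $O(N^2)$ maps $V\to[Q]$. The function
\[
\psi(X)=\EE\rk_{P(h,Y)}(X)-(1-\theta)|X|
\]
is submodular, and it can be evaluated exactly by computing the ranks of $O(N^2L^{2dQ})$ integer matrices. Its minimum over $X\subseteq E$ can therefore be found in time $f(d)N^{O(1)}$ \cite{GLS}.

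If the minimum is negative, then $E$ is dependent in dimension $d$ by Proposition~\ref{prop:hash}. Otherwise $\rk^0_d(X)\ge(1-\theta)|X|$ for all $X\subseteq E$, and $E$ is independent in dimension $d+1$ by Corollary~\ref{cor:criterion}.
\end{proof}

\section{Tensor codes over small fields}\label{sec:codes}

In this section, we prove Theorem~\ref{thm:codes}. We first merge the test configurations into a single configuration which nearly attains the generic rank on every set. We then add one random column. We assume that $N\ge 2$.

We use two facts about smooth projective geometrically connected curves over $\mathbb{F}_{p^2}$.
\begin{itemize}
\item For each $i\ge 1$, there is such a curve of genus at most $p^i$ with at least $p^i$ rational points \cite{GarciaStichtenoth}.
\item A curve of genus $\gamma$ has a closed point of each degree $t\ge 4\gamma+3$ \cite[Corollary 5.2.10]{Stichtenoth}.
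\end{itemize}

\begin{proposition}\label{prop:merge}
Fix $d$ and $0<\epsilon<1$. For every sufficiently large prime $p$ there is a constant $K$ with the following property. If $q=p^{2t}\ge N^K$, then there is a configuration $P'$ of dimension $d$ over $\mathbb{F}_q$ such that $\rk_{P'}(X)\ge(1-\epsilon)|X|$ for every $X$ with $\rk^0_d(X)=|X|$.
\end{proposition}

\begin{proof}
Implied constants may depend on $d$, $\epsilon$, and $p$. Apply Proposition~\ref{prop:hash} with $\epsilon/2$, and take $Q=\lceil 2/\eta\rceil$. Consider $H$ independent uniformly random maps $V\to[Q]$. By Hoeffding's inequality, two given vertices collide under more than $\eta H$ of them with probability at most $e^{-\eta^2H/2}$. So there is an $\eta$-universal family of size $O(\log N)$.

We obtain configurations $P_1,\dotsc,P_M$ over $\mathbb{F}_p$, with $M=O(\log N)$, such that each $X$ as in the statement satisfies $\rk_{P_j}(X)\ge(1-\epsilon/2)|X|$ for at least one $j$.

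Choose a curve over $\mathbb{F}_{p^2}$ of genus $\gamma\le pM$ with distinct rational points $y_0,y_1,\dotsc,y_M$. Let $G$ be the divisor $(M+2\gamma)y_0$. By the Riemann--Roch theorem, functions in $\mathcal{L}(G)$ can take arbitrary values at $y_1,\dotsc,y_M$. So there is a configuration $\widehat P$, with coordinates in $\mathcal{L}(G)$, whose value at $y_j$ is $P_j$ for each $j\ge1$.

If $K$ is large enough, then $t\ge 4\gamma+3$ and $t\ge 2\deg G/\epsilon$. Let $y$ be a closed point of degree $t$. Its residue field is $\mathbb{F}_q$, and we let $P'$ be the value of $\widehat P$ at $y$.

Given $X$, the matrix $R_X(\widehat P)$ has a nonzero minor $F$ of size $s$, where $(1-\epsilon/2)|X|\le s\le|X|$. As $F\in\mathcal{L}(sG)$, it vanishes at $y$ to order at most $s\deg G/t\le\epsilon|X|/2$. By Lemma~\ref{lem:local}(\ref{det}), we have $\rk_{P'}(X)\ge s-\epsilon|X|/2\ge(1-\epsilon)|X|$.
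\end{proof}

Theorem~\ref{thm:codes} is the bipartite case of the following statement.

\begin{theorem}\label{thm:universal}
Fix $d$ and one of the three types. For every sufficiently large prime $p$ there is a constant $K$ with the following property. If $q=p^{2t}\ge N^K$, then there is a configuration $P$ of dimension $d+1$ over $\mathbb{F}_q$ such that $\rk_P(E)=|E|$ for every $E$ with $\rk^0_d(E)=|E|$.
\end{theorem}

\begin{proof}
Take $P'$ from Proposition~\ref{prop:merge} with $\epsilon=1/(2d(d+2))$, and increase $K$ so that $K\ge(2d+2)(2d+4)$. Choose $x\in\mathbb{F}_q^V$ uniformly at random, and obtain $P$ from $P'$ by adding $x$ as a new column. In the bipartite type, add the two parts of $x$ to the two blocks. In all types, $\Omega$ is a stress of $P$ if and only if it is a stress of $P'$ and $\Omega x=0$.

Suppose that $P$ fails for some $E$. Then $E$ contains a set $C$ which is a circuit at $P$. Let $u$ be the number of vertices of $C$. As $C$ is independent in dimension $d$ and characteristic $0$, we have $|C|\le du$. By Lemma~\ref{lem:stressrank} applied to $C$, its stress $\Omega$ has rank at least $u/(d+2)$.

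Now fix a set $C$ on $u$ vertices with $\rk^0_d(C)=|C|$. The stresses of $P'$ supported on $C$ form a space of dimension at most $\epsilon|C|\le\epsilon du$, and this space does not depend on $x$. A fixed matrix of rank $\rho$ kills $x$ with probability $q^{-\rho}$. So the probability that $C$ is a circuit at $P$ is at most
\[
q^{\epsilon du-u/(d+2)}=q^{-u/(2d+4)}\le N^{-(2d+2)u}.
\]
There are at most $N^{2du}$ nonempty sets of at most $du$ edges. The probability that $P$ fails is therefore at most $\sum_{u\ge 1}N^{-2u}\le 1/3$.
\end{proof}

\section{Conjectural extensions}\label{sec:conjectures}

Theorem~\ref{thm:algorithm} concerns independent sets. For spanning sets, Remark~\ref{rem:spanning} gives only an additive error of $\epsilon n$, which says nothing in a fixed dimension. We expect the following, but we have not proved it.

\begin{conjecture}
For fixed $d$, there is a deterministic polynomial time algorithm which correctly reports either that a given graph is rigid in $\mathbb{R}^d$ or that it is not rigid in $\mathbb{R}^{d+1}$.
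\end{conjecture}

The direct analogue of Theorem~\ref{thm:drop} is not available here. Two large complete graphs glued along $d-1$ vertices are flexible in $\mathbb{R}^d$, but they have only three degrees of freedom in $\mathbb{R}^{d+1}$, however large they are.

\begin{remark}
The proof of Theorem~\ref{thm:codes} is not explicit, since the last parity check in each direction is random. It also requires $p$ to be large, because Lemma~\ref{lem:compare} is proved over $\mathbb{C}$. A version of that lemma over finite fields would be the natural route to characteristic $2$, the case most relevant to storage systems. The local search of Theorem~\ref{thm:search} does work for tensor codes in every characteristic, but it produces a different code for each pattern.
\end{remark}

\end{document}
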